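\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\HB}{H_{\rm BH}}
\newcommand{\size}[1]{[\![#1]\!]}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spec}{spec}

\title{Critical Behavior at the Mott Transition\\ of the Bose--Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the zero temperature equation of state of the Bose--Hubbard model near the edges of a Mott lobe, in every dimension $d$ and at small fixed hopping. The edges are given exactly by the energies of one added or one removed particle. At distance $\delta$ from an edge the doping is asymptotic to a constant times $\delta^{1/2}$ for $d=1$, $\delta|\log\delta|$ for $d=2$, and $\delta$ for $d\ge3$, as predicted by Fisher, Weichman, Grinstein and Fisher. The constants are identified. The proof separates two regimes. In the first, a convergent flow dresses the insulator, and the exclusion principle gives two gradients to every interaction that the flow generates. In the second, these gradients compensate the vanishing energy scale of the doped gas.
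\end{abstract}

\section{Introduction}

\subsection{Lattice bosons}

The Bose--Hubbard model is the basic example of a quantum phase transition out of an insulator that is created by the interaction \cite{FWGF,S}. It is realized with atoms in optical lattices \cite{Gr}. On the torus $\Lambda=(\Z/L\Z)^d$ its Hamiltonian is
\begin{equation}
\HB=-t\sum_{\langle x,y\rangle}(c_x^*c_y+c_y^*c_x)+\frac12\sum_xN_x(N_x-1),
\end{equation}
where the $c_x$ are bosonic annihilation operators, $N_x=c_x^*c_x$, and the first sum runs over nearest neighbor pairs. The repulsion is the unit of energy, and the occupation numbers are not restricted. With $N=\sum_xN_x$, the zero temperature pressure
\begin{equation}
P(\mu)=-\lim_{L\to\infty}L^{-d}\inf\spec(\HB-\mu N)
\end{equation}
exists by the usual subadditivity argument and is convex. The \emph{density} $\rho(\mu)$ is its derivative. Where $P$ is not differentiable, $\rho(\mu)$ stands for any number between the two one-sided derivatives.

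Fix an integer $n\ge1$. We call $E_L(j)$ the lowest eigenvalue of $\HB$ with $nL^d+j$ particles, and $E_L(j,p)$ the lowest one with total momentum $p$.

\subsection{The phase transition to first order in the hopping}

For $t=0$ one has $\rho(\mu)=n$ on the interval $n-1<\mu<n$. At its upper end the occupations $n$ and $n+1$ are degenerate, and at its lower end the occupations $n$ and $n-1$ are. To first order in $t$ the extra particles, or the holes, form a gas of hard-core bosons with hopping amplitude
\[
J_+=(n+1)t,\qquad J_-=nt .
\]
This gas is empty until its chemical potential $\delta$, measured from the bottom of the band, becomes positive. For small $\delta>0$ it is dilute. A dilute repulsive Bose gas with dispersion $\kappa p^2$, and with two-body scattering constant $g$ if $d\ge3$, is expected to have density asymptotic to
\begin{equation}\label{rhod}
\rho_d(\delta)=
\begin{cases}
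\dfrac1\pi\sqrt{\dfrac\delta\kappa}, & d=1,\\[3mm]
\dfrac{\delta\,|\log\delta|}{8\pi\kappa}, & d=2,\\[3mm]
\dfrac\delta g, & d\ge3 .
\end{cases}
\end{equation}
For continuum gases the corresponding formulas for the energy are theorems: see \cite{Gi,ARS} for $d=1$, \cite{LY2} for $d=2$, and \cite{D,LY1} for $d=3$. The three dimensional Bose--Hubbard model near zero density is treated in \cite{MNW}. In all these cases the state at $\delta<0$ is the vacuum.

A Mott insulator at $t>0$ is instead a correlated state, with a positive density of particle--hole pairs. These pairs shift the critical point and induce many-body forces of order $t^2$, with no definite sign, between the doped particles. Near the critical point such forces are much larger than the kinetic energy per particle. A truncated expansion in $t$ therefore does not determine the critical behavior. It does not even exclude a jump of the density before the one-particle gap has closed.

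\subsection{The phase transition at fixed hopping}

Fisher, Weichman, Grinstein and Fisher \cite{FWGF} predicted that, away from the tips of the lobes, the transition is continuous and obeys \eqref{rhod} with renormalized constants; see also \cite{S}. The prediction is supported by simulations \cite{BSZ}, and it underlies the strong coupling series for the phase boundary \cite{FM}.

The rigorous results known to us concern the insulating side. Fern\'andez, Fr\"ohlich and Ueltschi \cite{FFU} constructed the Mott phase and located its boundary to first order in $t$, for bounded occupation numbers. The stability of gapped product states and the existence of quasi-particle bands above them were proved by Yarotsky \cite{Y1,Y2}. Finite order effective Hamiltonians are constructed in \cite{DFFR}. For hard-core bosons in a staggered field at half filling, both an insulating and a condensed phase exist \cite{ALSSY}, but the transition itself is not described there. We know of no earlier derivation of the critical exponents at the edge of a Mott lobe, in any dimension.

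Our starting point is the work of Bonetto and Mastropietro \cite{BM} on a fermionic chain near the bottom of its band. They treat separately the energies above and below the distance to the critical point. In the first regime the Pauli principle replaces a product of two fields by a field times a gradient. The resulting gain cancels the small denominators of the second regime, so that the condition on the coupling is uniform up to criticality. Two regimes also appear in the recent proof of the Pokrovsky--Talapov law for interacting dimers \cite{GMRT}. In both works the limiting phase has no fluctuations and the system is one dimensional in space. We show that the same mechanism controls the transition out of a Mott insulator, in all dimensions.

\begin{theorem}\label{main}
Let $d,n\ge1$. There is $t_0=t_0(d,n)>0$ such that the following holds for $0<t<t_0$.
\begin{enumerate}
\item \emph{(Excitations.)} The limits
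\begin{align*}
\mu_\pm&=\pm\lim_{L\to\infty}\,[E_L(\pm1)-E_L(0)],\\
\varepsilon_\pm(p)&=\lim_{L\to\infty,\ p_L\to p}[E_L(\pm1,p_L)-E_L(\pm1)],\\
g_\pm&=\lim_{L\to\infty}L^d\,[E_L(\pm2)-2E_L(\pm1)+E_L(0)]\qquad(d\ge3)
\end{align*}
exist, and $\varepsilon_\pm(p)=\kappa_\pm p^2+O(p^4)$. The functions $\mu_\pm$ and $\kappa_\pm$ extend analytically to $|t|<t_0$. Up to errors $O(t^2)$,
\[
\mu_+=n-2dJ_+,\qquad \mu_-=n-1+2dJ_-,\qquad \kappa_\pm=J_\pm,\qquad g_\pm=2J_\pm/w_d ,
\]
where $w_d=(2\pi)^{-d}\int_{[-\pi,\pi]^d}\big(\sum_\alpha2(1-\cos p_\alpha)\big)^{-1}dp$.
\item \emph{(Insulating phase.)} If $\mu_-<\mu<\mu_+$ and $L$ is large, then $\HB-\mu N$ has a unique ground state, with $nL^d$ particles. Its gap converges to $\min\{\mu_+-\mu,\ \mu-\mu_-\}$.
\item \emph{(Doped phase.)} As $\delta\downarrow0$ at fixed $t$,
\begin{equation}\label{law}
\rho(\mu_\pm\pm\delta)=n\pm(1+o(1))\,\rho_d(\delta),
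\end{equation}
where $\rho_d$ is given by \eqref{rhod} with $\kappa=\kappa_\pm$ and $g=g_\pm$.
\end{enumerate}
\end{theorem}

Thus the Mott plateau is exactly $[\mu_-,\mu_+]$, and the strong coupling series for its endpoints converge. The transition is continuous, and at criticality the dispersion is quadratic. For $d\le2$ the induced forces drop out of \eqref{law}, and only the dressed mass remains. For $d\ge3$ they enter only through the interaction energy of two quasi-particles. The theorem says nothing about the tips of the lobes, where $t$ is not small, nor about long range order in the doped phase.

In Section 2 we treat the first regime, which consists of the excitations with energy of order one. We decouple them exactly from the states with at most two doped particles, by a flow that converges uniformly in the volume. The interactions left over are bounded by a small multiple of the kinetic energy, and this already settles the insulating phase. In Section 3 we treat the second regime, that of lengths up to the distance between doped particles. There the gradients gained in Section 2 allow us to localize in boxes containing a bounded number of particles. Apart from standard facts of analysis and the existence of thermodynamic limits, the proof is self-contained.

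\section{Elimination of the gapped excitations: the first regime}

Constants $C$ in this section depend only on $d$ and $n$. Distances $|x-y|$ and diameters refer to the graph metric.

\subsection{Representation by words}

We treat both edges together. Put $q_x=\pm(N_x-n)$ and $Q=\sum_xq_x$. Let $B=c$ for the upper sign and $B=c^*$ for the lower one. In the eigenbasis of $q$,
\begin{equation}\label{beta}
B|q\rangle=\beta_q|q-1\rangle,\qquad \beta_q^2\le(n+1)(1+|q|),\qquad t\beta_1^2=J:=J_\pm .
\end{equation}
With $\nu=\mu-n$ for the upper sign and $\nu=n-1-\mu$ for the lower one,
\begin{equation}\label{shift}
\HB-\mu N=H-\nu Q+L^d\big(\tfrac12n(n-1)-\mu n\big),
\end{equation}
where
\[
H=H_0-tT,\qquad H_0=\sum_xh(q_x),\qquad h(q)=\tfrac12q(q-1),\qquad
T=\sum_{\langle x,y\rangle}(B_x^*B_y+B_y^*B_x).
\]

We impose a cutoff $N_x\le M$. For given $L$ and large $M$, it changes neither a prescribed finite set of particle sectors nor the ground state energy for $\mu$ in a bounded set. All bounds will be uniform in $M$, and $M$ is always taken large enough for the given $L$.

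The levels $q=0,1$ are called \emph{low}, and the others \emph{high}. On low levels $h=0$. On high levels $h\ge1$ and $|q|\le2h$. Let $\pi$ be the projection on the high levels, and put $e_{qq'}=|q\rangle\langle q'|$ and $\hat B=\pi B\pi$.

A \emph{letter} is one of the one-site operators
\[
e_{qq'}\ \text{ with }(q,q')\ne(0,0),\qquad \pi,\qquad \hat B,\qquad \hat B^* .
\]
Their charges are $q-q'$, $0$, $-1$ and $1$. The last two letters are called \emph{unbounded}. The letter $e_{qq'}$ has input $q'$ and output $q$; the other three have high input and high output.

A \emph{word} $w$ is a tensor product of letters over a set $X_w\subset\Lambda$, with total charge zero and at most two unbounded letters. The empty word is the identity. A word has high input if one of its letters has, and low input otherwise; likewise for the output.

An \emph{interaction} is a formal sum $V=\sum_wv(w)w$ with translation invariant coefficients. Different formal sums may represent the same operator, which does no harm. For $\lambda\ge1$ let
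\[
\|V\|_\lambda=L^{-d}\sum_w|v(w)|\,e^{\lambda|X_w|+\diam X_w}.
\]
By translation invariance, for every site $x$,
\begin{equation}\label{anchor}
\partial_\lambda\|V\|_\lambda=\sum_{w:\,x\in X_w}|v(w)|\,e^{\lambda|X_w|+\diam X_w}.
\end{equation}
We regard $T$ as an interaction by writing $B=\beta_1e_{01}+\beta_0e_{-1,0}+\beta_2e_{12}+\hat B$, omitting any level that does not exist. Then $\|T\|_3\le C$.

A word is \emph{raising} if its output is high, its input is low, and at most two of its input levels equal $1$. The adjoint of a raising word is \emph{lowering}. A raising word consists of matrix units $e_{q_xq'_x}$, and
\[
[H_0,w]=\omega(w)\,w,\qquad \omega(w)=\sum_{x\in X_w}h(q_x)\ge1 .
\]
We put $\omega(w^*)=\omega(w)$. If $k\le2$ inputs equal $1$, neutrality gives $\sum q_x^2=2\omega+k$. At every site of $X_w$ either $q_x\ne0$ or $q_x'=1$. Hence, for raising and lowering words,
\begin{equation}\label{gain}
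\sum_{x\in X_w}s_x\le4\omega(w)+8\le12\,\omega(w),\qquad s_x:=1+|q_x|+|q_x'| .
\end{equation}

Let $w$ be raising or lowering, and let $w'$ be any word. On each common site, the product of the two letters is a multiple of a matrix unit. Whenever $e_{00}$ appears, we replace it by $1-e_{11}-\pi$. This writes $ww'$ and $w'w$ as sums of words, and it creates no unbounded letter. Summing over overlapping pairs, we obtain the commutator $[A,V]$ as an interaction whenever $A$ consists of raising and lowering words. We denote by $\omega A$ the interaction $A$ with each coefficient multiplied by $\omega(w)$.

\begin{lemma}\label{comm}
For such $A$ and for $\lambda\ge1$,
\[
\|[A,V]\|_\lambda\le C_1\,\|\omega A\|_\lambda\;\partial_\lambda\|V\|_\lambda,\qquad C_1=48(n+1).
\]
\end{lemma}

\begin{proof}
Consider an overlapping pair $w,w'$. A common site contributes at most $1+2e^\lambda\le e^{2\lambda}$ to the total weight of the words in the product. The diameter is subadditive on overlapping sets. So this total weight is at most the product of the weights of $w$ and $w'$, times the numerical factor produced by the unbounded letters of $w'$.

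There are at most two such letters. By \eqref{beta}, the factor is at most $2(n+1)\sum_{x\in X_w\cap X_{w'}}s_x$. For fixed $x\in X_w$, sum over the $w'$ containing $x$ using \eqref{anchor}. Then sum over $x$ using \eqref{gain}. The two orders of the product give another factor $2$.
\end{proof}

\subsection{The flow and its analyticity}

Write $V=V^\circ+V^++V^-$, where $V^+$ and $V^-$ collect the raising and the lowering words. We remove $V^\pm$ by a flow equation of the type of Wegner and Mielke \cite{W,Mi}. Generators that decouple only a few particle sectors are used in numerical work \cite{FDU}. The use of the energy of an excitation to pay for its size, as in \eqref{gain}, is familiar from \cite{DK,Y1}.

\begin{lemma}\label{flow}
There is $t_0>0$ such that, for complex $|t|<t_0$, there is an interaction
\[
V_\infty=-tT^\circ+R,\qquad \|R\|_1\le C|t|^2,
\]
which contains no raising or lowering word and has the following properties.
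\begin{enumerate}
\item For real $t$ it is real, self-adjoint and invariant under the lattice symmetries. The operator $\tilde H=H_0+V_\infty$ is conjugate to $H$ by a unitary that commutes with $Q$ and with the translations.
\item The coefficient of each nonempty word is analytic in $t$, and converges locally uniformly in $t$ as $L,M\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=V^+-V^-$ and solve
\begin{equation}\label{ode}
\dot V=-\omega\,(V^++V^-)+[A,V],\qquad V(0)=-tT .
\end{equation}
This is a polynomial differential equation in finitely many variables. As an operator identity it reads $\frac d{ds}(H_0+V)=[A,H_0+V]$.

We let the norm move with the solution. Define
\[
Y(s)=\|\omega A(s)\|_{\lambda(s)},\qquad \dot\lambda=-C_1Y,\qquad \lambda(0)=3 .
\]
As long as $\lambda\ge1$, Lemma \ref{comm} bounds the right derivative of the norm:
\[
\frac{d}{ds}\|V(s)\|_{\lambda(s)}\le-Y+(C_1Y+\dot\lambda)\,\partial_\lambda\|V\|_\lambda=-Y .
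\]
Therefore
\begin{equation}\label{apriori}
\|V(s)\|_{\lambda(s)}+\int_0^sY\le\|tT\|_3\le C|t| ,
\end{equation}
and $\lambda(s)\ge3-C_1C|t|>2$ for small $t$. In particular the solution exists for all $s$.

Since $\partial_\lambda\|V\|_\lambda|_{\lambda=1}\le\|V\|_2$, we also get $\int_0^\infty\|[A,V]\|_1\,ds\le C|t|^2$. So $\dot V$ is integrable and $V(s)$ has a limit $V_\infty$. The parts $V^\pm(s)$ are integrable by \eqref{apriori}, hence their limits vanish. Finally $\dot V^\circ=[A,V]^\circ$ gives the bound on $R$.

For real $t$ the equation preserves reality, self-adjointness and the lattice symmetries, so $A$ is anti-Hermitian. The solution of $\dot{\mathcal U}=A\,\mathcal U$, $\mathcal U(0)=1$, is unitary, and it converges because $A$ is integrable. Its limit is the required unitary.

The coefficients of $V(s)$ are analytic in $t$ and bounded uniformly in $s,L,M$. By Vitali's theorem the coefficients of $V_\infty$ are analytic too, and their Taylor coefficients are the limits of those of $V(s)$. The term of order $t^j$ in $V(s)$ solves a linear equation whose source involves only lower orders. By induction it contains only words of diameter at most $j$, whose matrix units have levels $|q|\le j+1$. Its coefficients on nonempty words are thus independent of $L$ and $M$ once $L>4j$ and $M>n+j+2$. Another application of Vitali's theorem proves the convergence.
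\end{proof}

\subsection{The effective Hamiltonian and the exclusion principle}

From now on $t>0$. Put
\[
a_x=(e_{01})_x,\qquad a_S=\prod_{x\in S}a_x,\qquad N_a=\sum_xa_x^*a_x .
\]
The $a_x$ commute with each other and $a_x^2=0$. For a bond $b=(x,\alpha)$, going from $x$ to $x+e_\alpha$, let
\[
D_b=a_{x+e_\alpha}-a_x,\qquad K=\sum_bD_b^*D_b .
\]
A \emph{gas Hamiltonian} is a self-adjoint expression
\begin{equation}\label{gas}
\K=JK+\sum_{x,y}j_{x-y}(a_x-a_y)^*(a_x-a_y)+\sum_{|S|=|S'|\ge2}c(S,S')\,a_S^*a_{S'}
\end{equation}
with real coefficients that are invariant under the lattice symmetries. The size of the perturbation is
\[
\size{\K-JK}=\sum_r|j_r|\,|r|^2+L^{-d}\sum_{S,S'}|c(S,S')|\,\diam(S\cup S')^2 .
\]
On $\Z^d$ the last term is replaced by the sum over translation classes. We use the same notation for the difference of two gas Hamiltonians.

The next lemma is the form taken here by the gain of \cite{BM}.

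\begin{lemma}\label{pauli}
For any two gas Hamiltonians, $\pm(\K-\K')\le\size{\K-\K'}\,K$.
\end{lemma}

\begin{proof}
Write $a_{x+r}-a_x$ as a sum along a shortest path. The Cauchy--Schwarz inequality gives
\begin{equation}\label{path}
\sum_x\|(a_{x+r}-a_x)\psi\|^2\le|r|^2\langle\psi,K\psi\rangle ,
\end{equation}
which takes care of the one-body terms. If $x\ne y$ belong to $S$, then $a_x^2=0$ implies
\begin{equation}\label{excl}
a_S=a_{S\setminus y}\,(a_y-a_x).
\end{equation}
Hence $\|a_S\psi\|^2$ is at most the average of $\|(a_y-a_x)\psi\|^2$ over the pairs $x\ne y$ in $S$. Use this in
$2|\langle a_S\psi,a_{S'}\psi\rangle|\le\|a_S\psi\|^2+\|a_{S'}\psi\|^2$, sum over translates, and apply \eqref{path}.
\end{proof}

We now sort the words of $V_\infty$ into four classes.
\begin{enumerate}
\item The empty word, whose coefficient we call $E_0$.
\item Nonempty words with low input and low output. These are the $a_S^*a_{S'}$ with $|S|=|S'|\ge1$.
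\item Words with high input and high output.
\item Words with high output and with low input containing at least three levels $1$, and their adjoints.
\end{enumerate}
The only words of $-tT^\circ$ outside the third class are the hoppings $-Ja_x^*a_y$. For even coefficients $\tau_r$ one has
\[
\sum_{x,y}\tau_{x-y}\,a_x^*a_y=\Big(\sum_r\tau_r\Big)N_a-\frac12\sum_{x,y}\tau_{x-y}(a_x-a_y)^*(a_x-a_y).
\]
So the second class adds up to $\nu_LN_a+\K_L$, where $\K_L$ is a gas Hamiltonian and
\begin{equation}\label{small}
\nu_L=-2dJ+O(t^2),\qquad \size{\K_L-JK}\le Ct^2 .
\end{equation}
By Lemma \ref{flow}, the terms of diameter larger than $R$ contribute at most $Ct^2e^{-R/2}$ to these two quantities. Consequently $\nu_L$ has a limit $\nu_\infty$, and the coefficients of $\K_L$ converge to those of a gas Hamiltonian $\K_\infty$ on $\Z^d$.

Let $\F$ be the subspace in which all sites are low. It is the state space of hard-core bosons, with vacuum $\Omega$.

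\begin{lemma}\label{compare}
There is $C_2$ such that, with $W=C_2t^2\sum_{|S|=3}e^{-\diam S}a_S^*a_S$, small $t$ and $|\nu|\le\frac1{10}$,
\begin{equation}\label{opineq}
\tilde H-E_0-\nu Q\ \ge\ \K_L-W-(\nu-\nu_L)N_a+\tfrac12H_0,\qquad \K_L-W\ge\tfrac12JK .
\end{equation}
Moreover, with $\delta=\nu-\nu_L$,
\begin{equation}\label{sandwich}
\inf\spec_{\F}(\K_L-W-\delta N_a)\ \le\ \inf\spec(H-\nu Q)-E_0\ \le\ \inf\spec_{\F}(\K_L-\delta N_a).
\end{equation}
\end{lemma}

\begin{proof}
Write $h_x=h(q_x)$. By \eqref{beta}, each of $\|\pi_x\psi\|^2$, $\|\hat B_x\psi\|^2$ and $\|\hat B_x^*\psi\|^2$ is at most $C\langle\psi,h_x\psi\rangle$. A word of the third class can be factorized as $F_y^*w''F'_x$, where $x,y\in X_w$, $\|w''\|\le1$ and $F,F'\in\{\pi,\hat B,\hat B^*\}$. Here we use that there are at most two unbounded letters. Thus
\[
|\langle\psi,w\psi\rangle|\le C\sum_{x\in X_w}\langle\psi,h_x\psi\rangle ,
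\]
and the whole third class is bounded below by $-CtH_0$.

A word of the fourth class with low input has no unbounded letter. Let $y$ be a site with high output, and let $S$ consist of three sites with input $1$. Then $w=\pi_y\,w\,a_S^*a_S$, so that $\pm(w+w^*)\le h_y+a_S^*a_S$. These words belong to $R$. The absolute values of the coefficients of the words of $R$ with $X_w\supset S$ add up to at most $Ct^2e^{-\diam S}$. So the fourth class is bounded below by $-Ct^2H_0-W$.

Since $\pm(Q-N_a)\le2H_0$, the first inequality in \eqref{opineq} follows. The second follows from Lemma \ref{pauli}, because $J\ge t$ and $\size{\K_L-W-JK}\le Ct^2$.

The compression of $\tilde H-E_0-\nu Q$ to $\F$ is $\K_L-\delta N_a$. This gives the upper bound in \eqref{sandwich}. For the lower bound, note that $\K_L-W-\delta N_a$ preserves the set of high sites and their levels. When these are fixed, its quadratic form is the form on $\F$, restricted to the states in which those sites are empty.
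\end{proof}

\noindent\textbf{Remark.} The induced interactions have size $t^2$, to be compared with an energy per particle of order $\delta$. A direct estimate would require $t^2\ll\delta$. After \eqref{excl} has been used on both sides of each term, the comparison is with $JK$, and the condition becomes $t^2\ll J$. It no longer involves the distance to the critical point.

\subsection{The spectrum in the insulating phase}

No word of the third or fourth class acts on a state of $\F$ with at most two particles. For $k=0,1,2$, the $k$-particle subspace of $\F$ is therefore invariant, and $\tilde H=E_0+k\nu_L+\K_L$ on it. On its orthogonal complement in the sector $Q=k$ we have $H_0\ge1$. There \eqref{opineq} with $\nu=\nu_L$ gives $\tilde H\ge E_0+k\nu_L+\frac12$.

On one-particle states, a gas Hamiltonian acts as multiplication by
\begin{equation}\label{disp}
\varepsilon(p)=J\sum_\alpha|1-e^{ip_\alpha}|^2+\sum_rj_r|1-e^{ip\cdot r}|^2 .
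\end{equation}
For $\K_L$ this function is nonnegative, vanishes at $p=0$, and is $O(t)$. So the lowest energy at $Q=0$ is $E_0$, and the lowest energy at $Q=1$ and momentum $p$ is $E_0+\nu_L+\varepsilon(p)$. For $\K_\infty$, the lattice symmetries give $\varepsilon(p)=\kappa p^2+O(p^4)$ with
\begin{equation}\label{kappa}
\kappa=J+\sum_rj_rr_1^2 .
\end{equation}
Together with \eqref{shift}, \eqref{small} and Lemma \ref{flow}, this proves part 1 of Theorem \ref{main}, except for the statements on $g_\pm$. In particular $\mu_+=n+\nu_\infty$ for the upper sign, and $\mu_-=n-1-\nu_\infty$ for the lower one.

By \eqref{opineq}, $H\ge E_0+\nu_LQ$ in every sector. Hence, for both signs and all $j\ge1$,
\[
E_L(\pm j)-E_L(0)\ge j\,[E_L(\pm1)-E_L(0)] .
\]
Inside the sector $Q=0$ the ground state is unique, with gap at least $\frac12$. Since $\mu_+-\mu_-<1$ for small $t$, part 2 follows.

\section{The dilute gas: the second regime in the doped phase}

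Until Section \ref{eos}, $\K$ is a fixed gas Hamiltonian of finite range with $\size{\K-JK}\le J/2$, acting on $\F$. Constants may now depend on $\K$. We write states as functions $\psi(S)$ of the occupied set, with the convention $\psi(S\cup x)=0$ if $x\in S$. We shall compare
\[
\Pi(\delta)=-\lim_{L\to\infty}L^{-d}\inf\spec(\K-\delta N_a)
\qquad\text{with}\qquad
\Pi_d(\delta)=\frac\theta{\theta+1}\,\delta\rho_d(\delta),
\]
where $\theta=2$ for $d=1$ and $\theta=1$ for $d\ge2$. In $\rho_d$ the constant $\kappa$ is given by \eqref{kappa}, and $g$ is defined in \eqref{gdef} below.

\subsection{Gradient representation}

Choose shortest paths in a translation covariant way, and write $a_y-a_x=\sum_b\sigma_{xy}(b)D_b$ with $\sigma_{xy}(b)\in\{0,\pm1\}$. For $|S|\ge2$ let $x,y$ be the first two points of $S$ in lexicographic order, and put $\sigma_S=\sigma_{xy}$ and $S^\circ=S\setminus y$. By \eqref{excl},
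\begin{gather}
\K=\sum_{b,b'}D_b^*\,\G_{bb'}D_{b'},\qquad
\G_{bb'}=G_{bb'}+\sum_{S,S'}c(S,S')\,\sigma_S(b)\sigma_{S'}(b')\,a_{S^\circ}^*a_{S'^\circ},\label{grad}\\
G_{bb'}=J\delta_{bb'}+\sum_{x,y}j_{x-y}\,\sigma_{xy}(b)\sigma_{xy}(b').\notag
\end{gather}
We view $\G$ as a self-adjoint operator on $\F$-valued functions of the bonds. It has three properties.
\begin{itemize}
\item[(a)] In each row of $\G-J$, the absolute values of all the coefficients add up to at most $\size{\K-JK}$. By Schur's test, $J/2\le\G\le3J/2$. This remains true if a symmetric set of terms of $\G-J$ is deleted.
\item[(b)] There is $R_0$ such that the sites involved in any one term, including the ends of $b$ and $b'$, are within distance $R_0$ of each other. A term not belonging to $G$ contains both a creation and an annihilation operator.
\item[(c)] If $b$ has direction $\alpha$, the sum of $G_{bb'}$ over the bonds $b'$ of direction $\alpha'$ is $J\delta_{\alpha\alpha'}+\sum_rj_rr_\alpha r_{\alpha'}=\kappa\delta_{\alpha\alpha'}$.
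\end{itemize}

The two-body problem at zero total momentum is described by an operator on scalar functions $\phi$ of the bonds of $\Z^d$:
\[
(\G_2\phi)(b)=\sum_{b',z}\langle a_0^*\Omega,\ \G_{bb'}\,a_z^*\Omega\rangle\,\phi(b'-z).
\]
It is symmetric, has range at most $2R_0$, and satisfies $\|\G_2-J\|\le\size{\K-JK}$. Also $(\G_2\phi)(b)=(G\phi)(b)$ for $|b|>R_0$. Put
\[
\E(f)=\langle\nabla f,\G_2\nabla f\rangle,\qquad \nabla f(x,\alpha)=f(x+e_\alpha)-f(x).
\]
If $f$ is even, $f(0)=0$ and $f-1$ has finite support, then for large $L$ the two-particle state $\psi(\{x,y\})=f(x-y)$ satisfies
\begin{equation}\label{two}
\langle\psi,\K\psi\rangle=L^d\,\E(f),\qquad \|\psi\|^2=\big(\tfrac12+o(1)\big)L^{2d}.
\end{equation}

For $d\ge3$ we define
\begin{equation}\label{gdef}
g=2\inf\big\{\E(f):\ f\text{ real and even},\ f(0)=0,\ \nabla f\in\ell^2,\ f-1\in\ell^{2d/(d-2)}\big\}.
\end{equation}
Multiplying $f-1$ by a slowly varying cutoff and using H\"older's inequality, we see that finitely supported $f-1$ give the same infimum. If $\G_2$ is replaced by $J$, the infimum is $J/w_d$, since $1/w_d$ is the capacity of a point.

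For $d=2$ we use a logarithmic profile instead. Fix a smooth radial function $U\le0$ on $\mathbb R^2\setminus\{0\}$, equal to $\log\|x\|$ for $\|x\|\le\frac14$ and to $0$ for $\|x\|\ge\frac12$. Let $u_R(r)=U(r/R)$ for $r\ne0$, and $u_R(0)=-\log R$. The second differences of $u_R$ are $O((1+|r|)^{-2})$, uniformly in $R$. Together with (c), this gives
\begin{equation}\label{log}
\|\nabla u_R\|^2=2\pi\log R+O(1),\qquad \|(\G_2-\kappa)\nabla u_R\|=O(1).
\end{equation}

\subsection{Trial states}

\begin{lemma}\label{trial}
$\liminf_{\delta\downarrow0}\Pi(\delta)/\Pi_d(\delta)\ge1$.
\end{lemma}

\begin{proof}
\emph{The case $d=1$.} Fix an integer $m$ and cut the ring into intervals of length $\ell=\lfloor m/\rho_1(\delta)\rfloor$. In each interval put $m$ particles, with wave function $\Psi(x_1/\ell,\dots,x_m/\ell)$. Here $\Psi$ is smooth and compactly supported in the simplex $0<x_1<\dots<x_m<1$. Its Rayleigh quotient can be taken arbitrarily close to the Dirichlet eigenvalue $\pi^2\sum_{i=1}^mi^2$.

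For large $\ell$ the particles are never within the range of the interaction, so only the one-body terms contribute. The energy of an interval is then $(\kappa+o(1))\ell^{-2}$ times the Rayleigh quotient. Since $\kappa\pi^2\ell^{-2}\sim\delta/m^2$,
\[
\liminf_{\delta\downarrow0}\frac{\Pi(\delta)}{\delta\rho_1(\delta)}\ge1-\frac1m\sum_{i=1}^m\frac{i^2}{m^2}\ge\frac23-\frac1m .
\]
Let $m\to\infty$.

\emph{The case $d\ge2$.} Let $f$ be real and even, with $f(0)=0$ and $f(r)=1$ for $|r|\ge R>R_0$. We use the Jastrow state
\[
\psi(S)=z^{|S|/2}\prod_{\{x,y\}\subset S}f(x-y).
\]
It satisfies $a_x\psi=\sqrt z\,F_x\psi$, where $F_x(S)=\prod_{y\in S}f(x-y)$. Let $\mathbb P$ be the probability measure proportional to $\psi(S)^2$, and let $M_f=\prod_r\max\{1,|f(r)|\}$. In the rest of this proof $C$ may depend on $M_f$, but not otherwise on $f$ or $R$. We have
\begin{gather}
\mathbb P(A\subset S)\le(zM_f^2)^{|A|},\qquad \mathbb P(x\in S)=z\,\mathbb E F_x^2\ge z(1-CzR^d),\label{corr}\\
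|(D_b\psi)(S)|\le\sqrt z\,M_f^2\,|\psi(S)|\sum_{y\in S}|\nabla f(b-y)| .\label{tele}
\end{gather}

Fix $x$, and consider the terms $\langle D_b\psi,\G_{bb'}D_{b'}\psi\rangle/\|\psi\|^2$ with $b=(x,\alpha)$, for all $\alpha$ and $b'$. The operators $\G_{bb'}$ preserve the number of particles in the ball of radius $3R$ about $x$. We split according to this number.

If it is zero, $D_b\psi$ vanishes. If it is one, only positions $y$ within $2R$ of $x$ contribute. For them
\[
(D_{b'}\psi)(S)=z\,\nabla f(b'-y)\,\psi(S\setminus y),
\]
and likewise for $b$. These configurations give $z^2\E(f)$ times the probability that the ball is empty, hence at most $z^2\E(f)$. By (a), \eqref{corr} and \eqref{tele}, the configurations with two or more particles give at most
\[
Cz^3\big(R^d\|\nabla f\|_2^2+\|\nabla f\|_1^2\big)\le Cz^3R^d\,\E(f).
\]
Altogether,
\[
\Pi(\delta)\ge\delta z(1-CzR^d)-z^2\E(f)(1+CzR^d).
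\]

Take $z=\rho_d(\delta)$. For $d\ge3$, fix $f$ with $2\E(f)$ close to $g$. For $d=2$, take $R=\delta^{-1/2}/|\log\delta|$ and $f=1+u_R/\log R$. Then $M_f=1$ and $zR^2\to0$, and $\E(f)\sim4\pi\kappa/|\log\delta|$ by \eqref{log}. In both cases $z\E(f)/\delta$ tends to a limit that is equal or arbitrarily close to $\frac12$. This gives the claim.
\end{proof}

\subsection{A fixed number of particles in a box}

Let $\Box$ be a cube with $\ell^d$ sites. Keep in \eqref{grad} only the terms all of whose sites lie in $\Box$. This defines $\G^\Box$ and $\K_\Box=D^*\G^\Box D$. Let $E(k,\ell)$ be the lowest eigenvalue of $\K_\Box$ with $k$ particles.

We identify a $k$-particle state with a symmetric function on $\Box^k$ that vanishes when two arguments coincide. Then
\begin{equation}\label{first}
\|\psi\|^2=\frac1{k!}\sum_{\Box^k}|\psi|^2,\qquad
\|D\psi\|^2:=\sum_{b\subset\Box}\|D_b\psi\|^2=\frac1{k!}\sum|\nabla\psi|^2,
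\end{equation}
where the last sum is over all the edges of $\Box^k$.

\begin{lemma}\label{few}
For fixed $k$, as $\ell\to\infty$,
\[
E(k,\ell)\ge(1-o(1))\times
\begin{cases}
\kappa\pi^2\ell^{-2}\sum_{i=0}^{k-1}i^2, & d=1,\\[1mm]
\binom k2\,4\pi\kappa\,\ell^{-2}/\log\ell, & d=2,\\[1mm]
\binom k2\,g\,\ell^{-d}, & d\ge3 .
\end{cases}
\]
\end{lemma}

\begin{proof}
The cases $k\le1$ are trivial. Let $\psi$ be a real ground state, normalized so that $\psi^2$ has mean $1$ on $\Box^k$. It suffices to consider subsequences along which $E(k,\ell)$ is at most a constant times the claimed bound, and we may pass to further subsequences. Since $\G^\Box\ge0$, every real test field $\xi=(\xi_b(S))$ satisfies
\begin{equation}\label{dual}
\langle\psi,\K_\Box\psi\rangle\ge2\langle\G^\Box\xi,D\psi\rangle-\langle\xi,\G^\Box\xi\rangle .
\end{equation}

\emph{The case $d=1$.} Rescale $\Box^k$ to $[0,1]^k$ and interpolate. By (a) and \eqref{first}, the resulting functions are bounded in $H^1$. Along a subsequence they converge weakly in $H^1$ and strongly in $L^2$ to a normalized symmetric function $\Psi$.

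Multiplying $\psi$ by $\prod_{i<j}\operatorname{sign}(x_i-x_j)$ does not change $|\nabla\psi|$, because $\psi$ vanishes on the diagonals. Hence $\Psi$ times the same sign is an antisymmetric $H^1$ function. Filling the lowest $k$ Neumann modes gives
\[
\int|\nabla\Psi|^2\ge\pi^2\sum_{i=0}^{k-1}i^2 .
\]

Let $\Phi$ be smooth, symmetric in its last $k-1$ variables, and compactly supported in $(0,1)^k$ away from the diagonals. Take $\xi_b(S)=\ell^{-1}\Phi(x/\ell,S/\ell)$ for the bond $b$ starting at $x$. By (b) and (c), $\G^\Box\xi=\kappa\xi+O(\ell^{-2})$ pointwise. So \eqref{dual} gives
\[
\liminf\ell^2E(k,\ell)\ge k\kappa\int\big(2\Phi\,\partial_1\Psi-\Phi^2\big).
\]
Letting $\Phi\to\partial_1\Psi$ in $L^2$, the right side tends to $\kappa\int|\nabla\Psi|^2$.

\emph{Reduction to two bodies for $d\ge2$.} Put $\gamma=1/\log\ell$ for $d=2$ and $\gamma=1$ for $d\ge3$. By our assumption, $\|D\psi\|^2\le C\gamma\ell^{d(k-1)}$. By Poincar\'e's inequality, after a choice of sign, the mean of $(\psi-1)^2$ is at most $C\gamma\ell^{2-d}$.

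Let $R=\ell(\log\ell)^{-1/4}$, and let $\Box'$ be the set of sites at distance more than $3R$ from the complement of $\Box$. For $|r|\le2R$, define $f_\ell(r)$ as the mean of
\[
\psi(z+r,\,z,\,x_3,\dots,x_k)
\]
over $z\in\Box'$ and $x_3,\dots,x_k\in\Box$. Jensen's inequality gives, on this ball,
\begin{equation}\label{fl}
f_\ell(0)=0,\qquad \sum|\nabla f_\ell|^2\le C\gamma,\qquad \sum(f_\ell-1)^2\le C\gamma\ell^2=o(R^d).
\end{equation}

To a function $\phi$ supported on the bonds inside this ball we associate the field
\[
(\iota\phi)_b(S)=\sum_{z\in S\cap\Box'}\phi(b-z),\qquad |S|=k-1 .
\]
With $\mathcal N=|\Box'|\,\ell^{d(k-2)}/(k-2)!$, we claim that
\begin{align}
\langle\iota\phi,D\psi\rangle&=\mathcal N\,\langle\phi,\nabla f_\ell\rangle,\label{i1}\\
\langle\iota\phi,\iota\phi'\rangle&=\mathcal N\big(\langle\phi,\phi'\rangle+o(1)\|\phi\|\,\|\phi'\|\big),\label{i2}\\
\|\G^\Box\iota\phi-\iota\G_2\phi\|^2&=o(\mathcal N)\,\|\phi\|^2\qquad\text{if $\phi$ is supported in $|b|\le R$},\label{i3}
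\end{align}
uniformly in $\phi$ and $\phi'$.

Equation \eqref{i1} is the definition of $f_\ell$. In \eqref{i2}, the terms in which both sums use the same $z$ give $(1+o(1))\mathcal N\langle\phi,\phi'\rangle$. The others are bounded by
\[
C\ell^{d(k-2)}\|\phi\|_1\|\phi'\|_1\le C\mathcal N(R/\ell)^d\|\phi\|\,\|\phi'\| .
\]

For \eqref{i3}, note that $\iota\phi$ lives far from the boundary of $\Box$, so $\G^\Box$ may be replaced by $\G$. If no point of $S$ is within $R_0$ of $b$, both fields equal $(\iota G\phi)_b(S)$ at $(b,S)$. Suppose that a point $z\in S$ is within $R_0$ of $b$. By the definition of $\G_2$, the two fields still agree at $(b,S)$, unless a second point of $S$ is within $2R$ of $b$, or $z$ is within $R_0$ of the boundary of $\Box'$. There are at most $C\mathcal N((R/\ell)^d+\ell^{-1})$ such pairs $(b,S)$, and on them both fields are bounded by $C\|\phi\|_\infty$. This proves \eqref{i3}.

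Now insert $\xi=\iota\phi$ in \eqref{dual}, with $\phi$ supported in $|b|\le R$ and $\|\phi\|^2=O(\gamma)$. Since $\mathcal N/\|\psi\|^2\sim k(k-1)\ell^{-d}$, we obtain
\begin{equation}\label{red}
E(k,\ell)\ge k(k-1)\,\ell^{-d}\Big(2\langle\G_2\phi,\nabla f_\ell\rangle-\langle\phi,\G_2\phi\rangle+o(\gamma)\Big).
\end{equation}

\emph{The case $d\ge3$.} By \eqref{fl}, a subsequence of $f_\ell$ converges pointwise to some $f$ with $f(0)=0$ and $\nabla f\in\ell^2$. On the cube $|r|_\infty\le R/d$ the mean of $f_\ell$ tends to $1$. The Sobolev--Poincar\'e inequality on this cube and Fatou's lemma then give $f-1\in\ell^{2d/(d-2)}$.

The limit $f$ is even. Indeed, by the symmetry of $\psi$, the sums defining $f_\ell(r)$ and $f_\ell(-r)$ differ only in $O(\ell^{d-1})$ values of $z$. Since $\psi(z,z,\dots)=0$, the sum of $\psi(z+r,z,\dots)^2$ over $z,x_3,\dots,x_k$ is at most $C|r|^2\ell^{d(k-1)}$. By Cauchy--Schwarz, $f_\ell(r)-f_\ell(-r)=O(\ell^{-1/2})$ for fixed $r$.

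So $f$ is admissible in \eqref{gdef}. In \eqref{red} take $\phi$ fixed and finitely supported, let $\ell\to\infty$, and then let $\phi\to\nabla f$ in $\ell^2$. The bracket tends to $\E(f)\ge g/2$.

\emph{The case $d=2$.} For $r\ne0$, Taylor's formula shows that the lattice Laplacian of $u_R$ equals $R^{-2}(\Delta U)(r/R)+O(|r|^{-4})$. On $\mathbb R^2\setminus\{0\}$ the function $\Delta U$ is smooth, is supported in an annulus, and has integral $-2\pi$. By \eqref{fl}, $|f_\ell(r)|\le C(\gamma|r|)^{1/2}$, and $f_\ell\to1$ in mean square on the rescaled annulus. Summation by parts gives
\[
\langle\nabla u_R,\nabla f_\ell\rangle=2\pi+o(1).
\]
Take $\phi=\gamma\nabla u_R$. By \eqref{log} and \eqref{fl}, replacing $\G_2$ by $\kappa$ in \eqref{red} costs $O(\gamma^{3/2})$. The bracket is therefore $(4\pi\kappa-2\pi\kappa+o(1))\gamma$, as required.
\end{proof}

The passage from boxes to infinite volume follows the cell method of Lieb and Yngvason \cite{LY1}. They drop the interactions between cells by positivity. Our interactions have no sign, and we use their gradient structure instead.

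\begin{lemma}\label{gaslaw}
As $\delta\downarrow0$, $\Pi(\delta)\sim\Pi_d(\delta)$. For $d\ge3$, the lowest two-particle eigenvalue of $\K$ on the torus is $(g+o(1))L^{-d}$.
\end{lemma}

\begin{proof}
Let $L$ be a multiple of $\ell$, and tile the torus by cubes of side $\ell$. The terms $JD_b^*D_b$ on bonds that cross a face are nonnegative. By (a) and (b), the other terms that cross a face are bounded below by $-\frac J2\sum D_b^*D_b$, where the sum runs over the bonds within distance $R_0$ of a face. Averaged over the translates of the tiling, this is at least $-C\ell^{-1}K\ge-C'\ell^{-1}\K$. Hence
\begin{equation}\label{loc}
\K\ge(1-C/\ell)\ \operatorname*{average}_{\rm tilings}\ \sum_\Box\K_\Box .
\end{equation}
With $\ell=L$, this inequality, Lemma \ref{few} and \eqref{two} prove the statement on two particles. In general it gives
\begin{equation}\label{cells}
\Pi(\delta)\le\ell^{-d}\max_k\big\{\delta k-(1-C/\ell)E(k,\ell)\big\}.
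\end{equation}

Fix an integer $m$, and choose $\ell=\ell(\delta)$ so that $\ell^d\rho_d(\delta)\to m$. In all dimensions, Lemma \ref{few} then reads
\begin{equation}\label{ak}
\liminf_{\delta\downarrow0}\frac{E(k,\ell)}\delta\ge\mathfrak a(k):=\sum_{i=0}^{k-1}\Big(\frac im\Big)^\theta\qquad\text{for each fixed }k .
\end{equation}

It remains to exclude large $k$. Let $E^0(k,\ell)$ be the lowest $k$-particle eigenvalue of the form $\|D\psi\|^2$ in $\Box$. For a $k$-particle state,
\[
\sum_x\|Da_x\psi\|^2=(k-1)\|D\psi\|^2,\qquad \sum_x\|a_x\psi\|^2=k\|\psi\|^2 .
\]
So $E^0(k,\ell)/k$ is nondecreasing in $k$. By (a), it follows that
\[
E(k,\ell)\ge\frac k{3k_1}E(k_1,\ell)\qquad\text{for }k\ge k_1 .
\]
Choose $k_1$ with $\mathfrak a(k_1)>6k_1$. For small $\delta$, all the terms with $k\ge k_1$ in \eqref{cells} are then negative. For the finitely many others we use \eqref{ak} and
\[
k-\mathfrak a(k)\le\sum_{i=0}^m\Big(1-\frac{i^\theta}{m^\theta}\Big)\le\frac{\theta\,m}{\theta+1}+1 .
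\]
Thus $\limsup\Pi(\delta)/(\delta\rho_d(\delta))\le\frac\theta{\theta+1}+\frac1m$. Let $m\to\infty$ and combine with Lemma \ref{trial}.
\end{proof}

\subsection{The equation of state}\label{eos}

We now return to the Bose--Hubbard model. Define $\kappa$ and $g$ by \eqref{kappa} and \eqref{gdef} for $\K_\infty$. The definitions of $\G$ and $\G_2$ make sense for it, and $\|\G_2-J\|\le Ct^2$. Hence $g=2J/w_d+O(t^2)$.

Let $\K^{(R)}$ and $W^{(R)}$ be obtained from $\K_\infty$ and $W$ by deleting the terms of diameter larger than $R$. For small $t$, independently of $R$, Lemma \ref{gaslaw} applies to both $\K^{(R)}$ and $\K^{(R)}-W^{(R)}$. These two Hamiltonians have the same constants $\kappa^{(R)}$ and $g^{(R)}$, because three-body terms enter neither $G$ nor $\G_2$. As $R\to\infty$ the operators $\G_2$ converge in norm, so that $\kappa^{(R)}\to\kappa$ and $g^{(R)}\to g$.

Let $\eta>0$. The coefficients of $\K_L$ converge and have uniform exponential tails. By Lemma \ref{pauli}, for all large $R$ and then all large $L$,
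\begin{equation}\label{trunc}
(1-\eta)\big(\K^{(R)}-W^{(R)}\big)\le\K_L-W\le\K_L\le(1+\eta)\K^{(R)} .
\end{equation}
By Section 2.4, $E_L(\pm2)-2E_L(\pm1)+E_L(0)$ is the lowest two-particle eigenvalue of $\K_L$, as soon as the latter is below $\frac12$. So \eqref{trunc} and Lemma \ref{gaslaw} show that the limit $g_\pm$ exists and equals $g$. This completes the proof of part 1.

Finally, consider the convex function
\[
\Pi_{\rm BH}(\delta)=P(\mu_\pm\pm\delta)-P(\mu_\pm)\mp n\delta .
\]
Apply \eqref{sandwich} with $\nu=\nu_\infty+\delta$. The difference $\nu_\infty-\nu_L$ does not contribute in the limit, since $N_a\le L^d$. At $\delta=0$ both sides of \eqref{sandwich} are $o(L^d)$. By \eqref{shift} and \eqref{trunc}, $\Pi_{\rm BH}(\delta)$ therefore lies between the pressures of the two gas Hamiltonians at the ends of \eqref{trunc}. We use Lemma \ref{gaslaw}, and then let $R\to\infty$ and $\eta\to0$. This gives
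\[
\Pi_{\rm BH}(\delta)\sim\Pi_d(\delta)\qquad(\delta\downarrow0).
\]
By convexity, for $0<s<1$,
\[
\frac{\Pi_{\rm BH}(\delta)-\Pi_{\rm BH}((1-s)\delta)}{s\delta}\ \le\ \pm\big(\rho(\mu_\pm\pm\delta)-n\big)\ \le\ \frac{\Pi_{\rm BH}((1+s)\delta)-\Pi_{\rm BH}(\delta)}{s\delta}.
\]
For fixed $\lambda>0$, the ratio $\Pi_d(\lambda\delta)/\Pi_d(\delta)$ tends to $\lambda^{1+1/\theta}$. Divide by $\rho_d(\delta)$, let $\delta\to0$ and then $s\to0$. Both sides tend to $1$, which proves \eqref{law} and Theorem \ref{main}. \qed

\medskip
\noindent\textbf{Remark.} The hopping matrix elements were used only through the growth bound in \eqref{beta} and through $\beta_1\ne0$. The proof therefore also covers the spin-$S$ magnet
\[
\frac12\sum_x(S^3_x)^2-t\sum_{\langle x,y\rangle}(S_x^+S_y^-+S_y^+S_x^-)
\]
in a magnetic field along the third axis. For small $t$, it gives the law \eqref{law} for the magnetization at both ends of every unsaturated plateau that is present at $t=0$.

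\end{document}
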